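\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ubt}{M_{\mathrm{ubt}}}
\newcommand{\tin}{\mathrm{in}}
\newcommand{\tout}{\mathrm{out}}
\newcommand{\tprev}{\mathrm{prev}}
\newcommand{\tnext}{\mathrm{next}}

\title{Long random monotone paths on simple polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Klee's \emph{Monotone Upper Bound Problem} compares the longest monotone
path on a $d$-polytope with $n$ facets to the $\Theta(n^{\lfloor d/2\rfloor})$
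vertices allowed by the Upper Bound Theorem. We study the same question for
a \emph{random} monotone path, that is, for the simplex algorithm with the
Random-Edge rule.

For every fixed $d\ge3$ other than $4$, we show that the worst-case expected
length is $n^{\lceil d/2\rceil-1}$, up to polylogarithmic factors. Thus random
paths essentially attain the Upper Bound Theorem in every odd dimension, and
miss it by a factor of about $n$ in every even dimension $d\ge6$.

In dimension $4$, where a monotone path can have quadratic length, the
worst-case expected length of a random one lies between $n^{4/3-o(1)}$ and
$O(n^{3/2})$.
\end{abstract}

\maketitle

\section{Introduction}

A run of the simplex algorithm traces a \emph{monotone path}: it follows
edges of a polytope, and a linear objective function increases at every step.
Klee~\cite{Klee} asked for the largest number $M(d,n)$ of vertices of such a
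path on a $d$-polytope with $n$ facets. By McMullen's Upper Bound
Theorem~\cite{McMullen}, the whole polytope has at most $\ubt(d,n)$ vertices,
a number of order $n^{\lfloor d/2\rfloor}$ for fixed~$d$. Extending the
examples of Klee and Minty~\cite{KM}, Amenta and Ziegler~\cite{AZ} showed that
several classical deterministic pivot rules can be forced to take this order
of steps. Pfeifle~\cite{Pfeifle} proved that $M(4,n)=\ubt(4,n)$ for all~$n$,
whereas $M(6,9)<\ubt(6,9)$ by Pfeifle and Ziegler~\cite{PZ}.

These long paths depend on a very particular choice at each vertex. The
\emph{Random-Edge} rule leaves the choice to chance: it follows an improving
edge selected uniformly at random. Let $E(d,n)$ be the largest expected number
of its steps, over all simple $d$-polytopes with at most $n$ facets, all
generic linear objective functions, and all start vertices. Clearly
\begin{equation}\label{eq:trivial}
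  E(d,n)\ \le\ M(d,n)\ \le\ \ubt(d,n).
\end{equation}

When the dimension grows with $n$, Random-Edge is not polynomial. Matou\v{s}ek
and Szab\'o~\cite{MS} showed this for abstract orientations of cubes (see
also~\cite{HZ}), and Friedmann, Hansen and Zwick~\cite{FHZ} for linear
programs. In fixed dimension much less is known. Kaibel, Mechtel, Sharir and
Ziegler~\cite{KMSZ} bounded the coefficient of the linear function $E(3,n)$.
Gillmann~\cite{Gillmann} proved that Random-Edge is linear on dual-to-cyclic
$4$-polytopes and on products of two polygons. The general upper bound of
G\"artner and Kaibel~\cite{GK} improves on the number of vertices by a factor
of order $\sqrt d$. For fixed $d\ge4$ we know of no published bounds beyond
$\Omega(n)$ and $O(n^{\lfloor d/2\rfloor})$.

We determine the exponent of $E(d,n)$ in every dimension but one.

\begin{maintheorem}
Fix $d\ge3$ and put $a=\lceil d/2\rceil-1$. If $d\ne4$, then
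\[
  \Omega\Big(\frac{n^a}{(\log n)^{a-1}}\Big)\ \le\ E(d,n)\ \le\
  \begin{cases} O(n^a\log n)&\text{if } d=6,\\ O(n^a)&\text{otherwise.}\end{cases}
\]
In dimension $4$,
\[
  \Omega\Big(\frac{n^{4/3}}{(\log n)^{1/3}}\Big)\ \le\ E(4,n)\ \le\ O(n^{3/2}).
\]
In particular, \eqref{eq:trivial} is tight up to a polylogarithmic factor if
and only if $d$ is odd.
\end{maintheorem}

The dependence on parity has a short explanation. At a vertex with equally
many incoming and outgoing edges, Random-Edge averages the probabilities on
the incoming edges. A long path must avoid shortcuts, so its distribution must
stay concentrated, and averaging works against this. In even dimension the
Upper Bound Theorem leaves few vertices of any other kind. In odd dimension
every vertex is unbalanced, and we exploit this to gather the distribution
again and again.

Our constructions start from the deformed products of~\cite{AZ}. Two further
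ideas come from earlier lower bounds: in~\cite{MS,FHZ} the activity of a fast
part of a counter keeps undoing the progress of a slow part, and in~\cite{FHZ}
delays of increasing length decide which digit moves next. The upper bound
uses the flow description of Random-Edge from~\cite{KMSZ}, together with the
standard proof of the discrete Cheeger inequality~\cite{Dodziuk}.

Section~\ref{sec:results} splits the Main Theorem into three statements. The
upper bound is proved in Section~\ref{sec:upper}. Section~\ref{sec:products}
provides the deformed products, which we then cut to obtain the lower bounds
in odd dimension (Section~\ref{sec:odd}) and in dimension~$4$
(Section~\ref{sec:four}).

\section{Main results}\label{sec:results}

All polytopes are simple. An \emph{objective function} is linear and not
constant on any edge, and it directs each edge towards the larger value. All
implied constants may depend on $d$, and on nothing else.

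\begin{definition}
An \emph{AOF-orientation} is an acyclic orientation of the graph of a polytope
with a unique sink in every nonempty face. The \emph{random path} from a start
vertex repeatedly follows a uniformly chosen outgoing edge until it reaches
the sink.
\end{definition}

Every objective function induces an AOF-orientation, and our upper bound needs
no other geometric input.

\begin{theorem}\label{thm:upper}
Let $d=2m\ge4$. For any AOF-orientation of a $d$-polytope with at most $n$
facets and any start vertex, the expected length of the random path is
$O(n^{3/2})$ if $d=4$, is $O(n^2\log n)$ if $d=6$, and is $O(n^{m-1})$ if
$d\ge8$.
\end{theorem}

\begin{theorem}\label{thm:odd}
Let $d=2m+1\ge3$. For all large $n$ there are a $d$-polytope with at most $n$
facets, an objective function and a start vertex for which the random path has
length $\Omega\big(n^m/(\log n)^{m-1}\big)$ with probability $1-O(1/n)$.
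\end{theorem}

\begin{theorem}\label{thm:four}
For all large $n$ there are a $4$-polytope with at most $n$ facets, an
objective function and a start vertex for which the random path has length
$\Omega\big(n^{4/3}/(\log n)^{1/3}\big)$ with probability $1-O(1/n)$.
\end{theorem}

These statements imply the Main Theorem. For odd $d$, combine
Theorem~\ref{thm:odd} with~\eqref{eq:trivial}. For even $d\ge6$, combine
Theorem~\ref{thm:upper} with the inequality $E(d,n+2)\ge E(d-1,n)$, which one
sees by starting in the top facet of a prism. For $d=4$, use
Theorems~\ref{thm:upper} and~\ref{thm:four}.

\begin{remark}
For fixed $d\ne4$, the worst cases over AOF-orientations and over linear
programs therefore agree up to polylogarithmic factors. We do not determine
the exponent for $d=4$, and we make no claim about dimensions that grow
with~$n$.
\end{remark}

\section{Bounding random paths in even dimension}\label{sec:upper}

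\subsection{Balanced vertices}

Fix a polytope, an orientation and a start vertex as in
Theorem~\ref{thm:upper}. We use the following standard facts
(\cite[Chap.~8]{Ziegler}, \cite{JKK}, \cite{McMullen}). Every nonempty face
has a unique source. The number $h_j$ of vertices of in-degree $j$ satisfies
\[
  h_j\ =\ h_{d-j}\ \le\ \binom{n-d+j-1}{j}.
\]
Call a vertex \emph{balanced} if it has in-degree $m$ and is not the start
vertex, and \emph{exceptional} otherwise. There are $O(n^m)$ vertices in all,
and the number $X\ge1$ of exceptional ones is $O(n^{m-1})$.

Let $p(v)$ be the probability that the random path visits $v$, divided by the
out-degree of~$v$; at the sink put $p=0$. An edge $u\to v$ is used with
probability $p(u)$, so
\begin{equation}\label{eq:mean}
  p(v)\ =\ \frac1m\sum_{u\to v}p(u)\qquad\text{for every balanced vertex } v.
\end{equation}
The \emph{energy} of a function $g$ on the vertices is
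$\En(g)=\sum_{u\to v}\big(g(u)-g(v)\big)^2$, summed over all edges.

\begin{lemma}\label{lem:energy}
For every $\lambda>0$, the function $g=\min(p/\lambda,1)$ satisfies
$\En(g)\le2dX$.
\end{lemma}

\begin{proof}
For $x\ge0$ let $\psi(x)=\int_0^x\max(1-s,0)\,ds\in[0,\frac12]$. Since $\psi'$
is nonincreasing and $1$-Lipschitz,
\begin{equation}\label{eq:jensen}
  \psi(y)\ \le\ \psi(x)+\psi'(x)(y-x)-\tfrac12\big(\psi'(x)-\psi'(y)\big)^2 .
\end{equation}
Put $z=p/\lambda$, so that $\psi'(z)=1-g$, and define
\[
  \Delta(v)\ =\ \operatorname{outdeg}(v)\,\psi(z(v))-\sum_{u\to v}\psi(z(u)).
\]
Each edge contributes once with either sign, so $\sum_v\Delta(v)=0$. If $v$ is
balanced, add up~\eqref{eq:jensen} with $x=z(v)$ and $y=z(u)$ over its
incoming edges. The linear terms cancel by~\eqref{eq:mean}, leaving
$\Delta(v)\ge\frac12\sum_{u\to v}(g(u)-g(v))^2$. If $v$ is exceptional, then
$\Delta(v)\ge-d/2$. Hence the edges entering balanced vertices contribute at
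most $dX$ to the energy. There are at most $dX$ other edges, and each
contributes at most~$1$.
\end{proof}

\subsection{An isoperimetric inequality}

Number the vertices $v_1,v_2,\dots$ so that all edges point forward. The edge
$v_i\to v_j$ is \emph{present at time $t$} if $i\le t<j$. A set $S$ of
vertices has \emph{width at most $r$} if at every time at most $r$ edges with
tail in $S$ are present. Write $\partial S$ for the set of edges with exactly
one endpoint in~$S$.

\begin{lemma}\label{lem:iso}
If $S$ has width at most $r$, where $r\ge1$, then
\[
  |S|\ =\ O\big(r^{1/(m-1)}\,(|\partial S|+X)\big).
\]
\end{lemma}

\begin{proof}
A set $R$ of $m-1$ facets is \emph{active} at time $t$ if some edge that is
present at time $t$ and has its tail in $S$ lies in all facets of~$R$. At most
$\rho=2^dr$ sets are active at any time, and none at time~$0$.

An \emph{activation} is a pair $(R,t)$ such that $R$ is active at time $t$ but
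not at time $t-1$. In this case $v_t\in S$, and $v_t$ lies in the
$(m+1)$-dimensional face $\bigcap R$. In particular there are at most $2^d$
activations for each~$t$. If $v_t$ is balanced, it has only $m$ outgoing
edges, so one of its $m+1$ edges in $\bigcap R$ is incoming. That edge is
present at time $t-1$, so its tail is not in $S$, and it belongs to
$\partial S$. The total number $A$ of activations therefore satisfies
\[
  A\ \le\ 2^d\,(|\partial S|+X).
\]

For a balanced vertex $v$, let $D(v)$ be the set of the $m$ facets that
contain all outgoing edges of~$v$. Then $v$ is the source of the face
$\bigcap D(v)$, so $D(v)$ determines~$v$. If $v=v_t\in S$, then all
$(m-1)$-subsets of $D(v)$ are active at time~$t$.

Cut the times $1,2,\dots$ into consecutive intervals, closing an interval as
soon as it contains at least $\rho$ activations. Let $\F_I$ be the family of
sets that are active at some time of the interval~$I$. Such a set was either
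active just before $I$ or is activated during~$I$. Hence $|\F_I|\le3\rho$.
Moreover $\sum_I|\F_I|\le2A$, because nothing is active before the first
interval, and every later interval is preceded by one with at least $\rho$
activations.

At most $|\F_I|^{m/(m-1)}$ sets of size $m$ have all their $(m-1)$-subsets in
$\F_I$. To see this, write them as increasing $m$-tuples and apply the
Loomis--Whitney inequality~\cite{LW}: the $(m-1)$st power of the size of a
finite set of $m$-tuples is at most the product of the sizes of its $m$
projections that omit one coordinate. Consequently the number of balanced
vertices in $S$ is at most
\[
  \sum_I|\F_I|^{m/(m-1)}\ \le\ 2A\,(3\rho)^{1/(m-1)}.
\]
The remaining vertices of $S$ number at most~$X$.
\end{proof}

\subsection{Counting the likely vertices}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
For $0<\lambda\le1$, let $N(\lambda)$ be the number of vertices with
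$p(v)\ge\lambda$. With $g$ as in Lemma~\ref{lem:energy}, put
$h=\max(2g-1,0)$ and $H=\sum_vh(v)^2$. Then $N(\lambda)\le H$ and
$\En(h)\le8dX$.

For $0<\theta<1$, every vertex of $S_\theta=\{v:h(v)^2>\theta\}$ has
$p(v)>\lambda/2$. The random path uses at most one of the edges present at a
given time, so $S_\theta$ has width at most $2/\lambda$. Put
$\omega=(2/\lambda)^{1/(m-1)}$. Integrating Lemma~\ref{lem:iso} over $\theta$
and applying the Cauchy--Schwarz inequality, we get
\[
  H\ =\ \int_0^1|S_\theta|\,d\theta
   \ \le\ C\omega\Big(\sum_{u\to v}\big|h(u)^2-h(v)^2\big|+X\Big)
   \ \le\ C\omega\Big(\sqrt{8dX}\,\sqrt{2dH}+X\Big)
\]
for a constant $C$. It follows that $H=O(\omega^2X)$, and so
\[
  N(\lambda)\ =\ O\Big(\min\big(n^m,\ n^{m-1}\lambda^{-2/(m-1)}\big)\Big).
\]
The expected length of the path is at most
$d\sum_vp(v)=d\int_0^1N(\lambda)\,d\lambda$. For $m\ge4$ the function
$\lambda^{-2/(m-1)}$ is integrable, and we obtain $O(n^{m-1})$. For $m=3$,
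splitting the integral at $\lambda=1/n$ gives $O(n^2\log n)$. For $m=2$,
splitting it at $\lambda=n^{-1/2}$ gives $O(n^{3/2})$.
\end{proof}

\section{Deformed products with prescribed directions}\label{sec:products}

For $K\ge3$, let $X_K$ be the $2K$-gon with vertices $(\pm j(K-j),\,j)$,
$0\le j\le K$. The second coordinate of a vertex is its \emph{height}, and the
vertices of heights $0$ and $K$ are the \emph{poles}. The next lemma is an
instance of the deformed product of Amenta and Ziegler~\cite{AZ}.

\begin{lemma}\label{lem:product}
Let $Q$ be a polytope with objective function $f$, and let
$\sigma:\{0,\dots,K\}\to\{\pm1\}$ take both values on $\{1,\dots,K-1\}$. There
is a polytope $Q'\subset Q\times\R^2$, combinatorially equivalent to
$Q\times X_K$ and retaining the facet inequalities of~$Q$, on which the last
coordinate
\begin{enumerate}
\item[(a)] directs all edges coming from $X_K$ towards greater height, and
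\item[(b)] directs the face $Q\times\{s\}$ as $\sigma(j)f$ does, for each
  vertex $s$ of height~$j$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the assumption on $\sigma$, there are reals $\theta_j$ of sign $\sigma(j)$
with
\[
  2\sum_{0<j<K}\theta_j\ =\ (K-1)(\theta_0+\theta_K).
\]
Put $\xi_0=0$ and $\xi_j=\xi_{j-1}+(K-2j+1)(\theta_j-\theta_{j-1})$. Summation
by parts gives $\xi_K=0$. Let $X(t)$ be the polygon with vertices
$\big(\pm(j(K-j)+t\xi_j),\ j+t\theta_j\big)$. For small $|t|$ its edges are
parallel to those of $X_K$. It is thus defined by inequalities with fixed
normals whose right-hand sides are affine in~$t$. For small $\eta>0$,
\[
  Q'\ =\ \big\{(z,x):\ z\in Q,\ x\in X(\eta f(z))\big\}
\]
is a small perturbation of $Q\times X_K$, which gives the combinatorial type
and~(a). On $Q\times\{s\}$ the last coordinate equals $j+\eta\theta_jf(z)$,
which gives~(b).
\end{proof}

\section{Realizing long random paths in odd dimension}\label{sec:odd}

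In this section $d=2m+1$, and we prove Theorem~\ref{thm:odd}.

\subsection{Outline of the construction}

Our polytope is a counter whose $m$ digits are polygons, together with one
more coordinate $w\in[0,1]$. The fastest digit drives $w$ back and forth.
Each position of a slower digit is stretched into a row of $\Theta(\log n)$
edges, along which the random path drifts forward. Every sweep of $w$ pulls
the path through a bottleneck and releases it near the middle of the row. A
slow digit can therefore advance only after $w$ has come to rest. All digits
share the same coordinate~$w$, so each costs just two dimensions.

We use the parameters
\[
  k=\lceil4(d+1)\ln n\rceil,\qquad b_0=4mk,\qquad \tau=B_0=2db_0,\qquad
  b_1=\tau+1,
\]
and, recursively,
\[
  B_i=\tau+2db_i\quad(i\ge1),\qquad
  \ell_i=B_{i-1}+\tau,\quad b_i=2(\ell_i+k)+1\quad(i\ge2).
\]
For $i\le m$ all these numbers are $\Theta(\log n)$, and $B_0<B_1<\dots<B_m$.

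\subsection{Step I: The counter}

Start with the segment $[0,1]$ and the objective function $w$, which we call
\emph{level~$0$}. Apply Lemma~\ref{lem:product} $m$ times to add
\emph{levels} $1,\dots,m$.
\begin{itemize}
\item Level $1$ is $X_N$ with $N+1=J(\tau+1)$ and $J\ge3$. Its heights form
  $J$ \emph{blocks} of $\tau+1$ consecutive values. The sign $\sigma_1$ is
  constant on each block and alternates from block to block.
\item Each level $i\ge2$ is $X_K$, with $\sigma_i(j)=(-1)^j$ for $0<j<K$,
  $\sigma_i(0)=\sigma_i(1)$ and $\sigma_i(K)=\sigma_i(K-1)$.
\end{itemize}
Call the resulting polytope $P_0$ and its objective function~$f$. If the
levels are at heights $j_1,\dots,j_m$, their \emph{directions} are
\[
  \delta_m=+1,\qquad \delta_{i-1}=\delta_i\,\sigma_i(j_i)\quad(1\le i\le m).
\]
The edges of level $i$ point upwards if $\delta_i=+1$ and downwards otherwise.
They lead from one pole, the \emph{origin} of the level, to the other, its
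\emph{target}. For level~$0$ the poles are $w=0$ and $w=1$. A step that
changes $\sigma_i(j_i)$ is a \emph{flip} of level~$i$. It exchanges origin and
target on all levels below~$i$.

\subsection{Step II: The hourglasses}

For $i\ge2$ we define a plane binary tree $T_i$. Each of the two children of
the root begins a path of $k$ nodes. Each node of these paths has a leaf as
its child on the inner side. The outer child of the last node of either path
is the root of a balanced binary tree with $\ell_i$ leaves, called a
\emph{wing}. From left to right, $T_i$ thus has $\ell_i$ wing leaves, $2k$
central leaves, and $\ell_i$ wing leaves. We need two properties.
\begin{enumerate}
\item[(T1)] For large $n$, every path from the root to a leaf has at most $2k$
  inner nodes.
\item[(T2)] A uniformly random descent from the root enters a wing with
  probability $2^{-k}$.
\end{enumerate}

Choose disjoint open intervals $Z_2,\dots,Z_m\subset(0,1)$, and let
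\[
  W=\{(x,x',w):\ x,x'\ge0,\ 0\le w\le1\}.
\]
An edge of a polyhedron in $W$ is a \emph{strand} if $w$ is not constant on
it. The wedge $W$ itself has a single strand.

\begin{lemma}\label{lem:hourglass}
There is a simple polyhedron $H_i$, obtained from $W$ by adding $O(\log n)$
inequalities $\alpha x+\alpha'x'\ge\beta w+\gamma$ with $\alpha,\alpha'>0$,
whose strands form two plane copies of $T_i$ with their roots joined by a
strand. One copy rises from its root to leaves in the plane $w=1$, and the
other descends to leaves in the plane $w=0$. The inner nodes have distinct
$w$-coordinates in $Z_i$, and there are no vertices besides nodes and leaves.
\end{lemma}

\begin{proof}
Assign values $w\in Z_i$ as required to the inner nodes, and insert the nodes
one at a time, parents first. Suppose that a node of the upper copy with value
$t$ is to be placed on a strand that currently ends in the plane $w=1$. Let
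$s,s'$ be the slacks of the two facets containing this strand, and add the
inequality $s+s'\ge\eta(w-t)$. For small $\eta>0$ it cuts off only the top
vertex of the strand, and the strand now forks at $w=t$. The lower copy is
treated symmetrically.
\end{proof}

For $w\notin Z_i$, the horizontal section of $H_i$ is bounded by two rays and
a convex chain that meets $2(\ell_i+k)$ strands. Along the chain one of
$x,x'$ increases and the other decreases.

\subsection{Step III: The polytope and its graph}

A vertex $s$ of the polygon of level $i$ corresponds to two facets of $P_0$;
let $x_s,x_s'$ be their slacks. Put $H(s)=H_i$ if $i\ge2$ and $s$ is not a
pole, and $H(s)=W$ otherwise. For small $\e>0$, let $P$ be the set of points
of $P_0$ with
\[
  (x_s/\e,\ x_s'/\e,\ w)\ \in\ H(s)\qquad\text{for all } s.
\]
The polytope $P$ has $O(N+K\log n)$ facets.

\begin{proposition}\label{prop:graph}
For small $\e$, the polytope $P$ is simple. A vertex of $P$ is given by
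vertices $s_1,\dots,s_m$ of the polygons, a value $w$, and for each $i$ a
point with this $w$-coordinate on a strand of $H(s_i)$. Here either
$w\in\{0,1\}$, or exactly one of the points is an inner node, whose level we
call \emph{pinned}. The edges that improve $f$ are the following.
\begin{itemize}
\item \emph{Type $0$.} If level $0$ is not at its target, move $w$ in
  direction $\delta_0$. All points slide along their strands until one of them
  meets a node or a leaf. There are two such edges if the pinned point is at a
  fork in this direction, and one otherwise.
\item \emph{Type $i\ge1$.} If level $i$ is neither pinned nor at its target,
  keep $w$ and the other points fixed, and move the $i$th point to the next
  strand in direction~$\delta_i$. The last strand at $s_i$ is followed by the
  first strand at the next vertex of the polygon. There are two such edges at
  the origin, and one otherwise.
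\end{itemize}
\end{proposition}

\begin{proof}
The inequalities added at $s$ are strict unless $x_s+x_s'=O(\e)$. At any
point of $P$, the tight inequalities of one level therefore involve only $w$
and the two slacks of a single vertex of that polygon. A vertex of $P$ needs
$2m+1$ independent tight inequalities. So it lies within $O(\e)$ of an edge
$[0,1]\times s_1\times\dots\times s_m$ of~$P_0$.

Near this edge, $w$ and the slacks $x_i,x_i'$ belonging to the $s_i$ are
affine coordinates, and $P$ is defined by the $m$ conditions
$(x_i/\e,x_i'/\e,w)\in H(s_i)$. At a vertex each of these points lies on a
strand, and $w$ is fixed by an end of $[0,1]$ or by an inner node. The
intervals $Z_i$ are disjoint, so only one of these reasons applies, and
exactly $d$ inequalities are tight. Releasing the end of $[0,1]$, or one of
the three inequalities at the inner node, gives an edge on which $w$ changes.
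Releasing an inequality of an unpinned level moves its point along a
horizontal section. The rays of that section continue as edges of $P$ to the
neighboring vertices of the polygon.

In these coordinates
$f=\mathrm{const}+\theta w+\sum_i(\alpha_ix_i+\alpha_i'x_i')$, where $\theta$
has sign~$\delta_0$. On an edge where $w$ changes, the sum contributes only
$O(\e)$, so $\theta$ decides the direction. Rays are directed like the
corresponding edges of~$P_0$. If $s_i$ is not a pole, then $\alpha_i$ and
$\alpha_i'$ have opposite signs, so the chain between the two rays is directed
in the same way as they are.
\end{proof}

\subsection{Step IV: Following the random path}

We start at the vertex where every level is at its origin.

\begin{lemma}\label{lem:typical}
Suppose that $P$ has at most $n$ facets. With probability $1-O(1/n)$, the
random path has the following properties.
\begin{enumerate}
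\item[(P1)] For $0\le i\le m$, whenever an edge of type $i$ is available at
  $2db_i$ consecutive steps, at least $b_i$ of these steps have type~$i$.
\item[(P2)] The path never passes from the root of a tree into one of its
  wings without an intervening flip.
\end{enumerate}
\end{lemma}

\begin{proof}
Given the past, an available type is chosen with probability at least $1/d$.
By Chernoff's bound, (P1) fails for a given $i$ and a given first step with
probability at most $e^{-b_i/4}\le e^{-k/4}\le n^{-d-1}$. The two edges at a
fork are equally likely, so by~(T2), property (P2) fails for a given first
step with probability at most $2^{-k}$. The path has at most $n^d$ steps, and
a union bound finishes the proof.
\end{proof}

\begin{lemma}\label{lem:counter}
Assume (P1) and (P2). Then every flip of level $i$ happens at a moment when
all levels below $i$ are at their targets.
\end{lemma}

\begin{proof}
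Cut the path after each flip, and call the pieces \emph{phases}. Directions
are constant within a phase, up to its last step. The \emph{reserve} of an
unpinned level $i\ge1$ is the number of steps of type $i$ that it could make
in a row before one of them is a flip; it is infinite if no flip lies ahead.
We prove the lemma by induction on the phases, together with this invariant:
\begin{equation}\label{eq:invariant}
  \text{when a phase begins, level $0$ is at its origin and all reserves are
  at least $\tau$.}
\end{equation}
The invariant holds at the start vertex. Consider a phase that begins in such
a state and ends with a flip. We make three observations.

(a) \emph{If the phase has more than $B_j$ steps, then level $j$ is at its
target after $B_j$ steps.} By~(T1), level $0$ needs at most $b_0$ steps of
type $0$ to reach its target, and until then such a step is always available.
So (P1) gives the claim for $j=0$. From step $\tau$ on, no level is pinned. A
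level $j\ge1$ flips or reaches its target within $b_j$ steps of type~$j$,
wherever it is. Applying (P1) to the next $2db_j$ steps gives the claim
for~$j$.

(b) \emph{For $j\ge2$, the reserve of level $j$ is at least $\ell_j$ just
after $w$ has crossed $Z_j$.} This is clear if level $j$ is at a pole.
Otherwise its point has passed through both roots of $H_j$. By~(P2) it is now
on a central strand, with a whole wing ahead of it. Apart from this one
crossing, the reserve changes only through steps of type $j$, each of which
lowers it by at most one.

(c) \emph{The phase has more than $\tau$ steps.} Indeed, all reserves begin at
$\tau$ or more, and a crossing of $Z_j$ leaves a reserve of at least
$\ell_j\ge\tau$. By~(a), $w$ has therefore crossed every $Z_j$ before the
flip.

Let the flip be of level~$i$. By~(a), the phase has at most $B_i$ steps. It
has more than $B_{i-1}$ steps: this is~(c) if $i=1$, and follows from~(b) and
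$\ell_i\ge B_{i-1}$ if $i\ge2$. By~(a) again, all levels below $i$ are at
their targets when the flip occurs.

It remains to check~\eqref{eq:invariant} for the next phase. The levels below
$i$ are now at their origins. Level $i$ is at the beginning of a new block if
$i=1$, and on the first strand of a new hourglass if $i\ge2$. In all these
cases the reserve is at least~$\tau$. By~(b), a level $j>i$ has reserve at
least $\ell_j-B_i\ge\ell_j-B_{j-1}=\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:odd}]
Choose $N=\Theta(n)$ and $K=\Theta(n/\log n)$ such that $P$ has at most $n$
facets, and assume (P1) and (P2). A \emph{run} of level $i$ is a maximal part
of the path during which $\delta_i$ is constant. By Lemma~\ref{lem:counter},
and because all levels are at their targets at the sink, each run leads from
one pole to the other. A run of level $i\ge2$ therefore contains $K-2$ flips
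of that level, and so consists of $K-1$ runs of level $i-1$. A run of level
$1$ has at least $N$ steps. Hence the path has at least
\[
  N(K-1)^{m-1}\ =\ \Omega\big(n^m/(\log n)^{m-1}\big)
\]
steps.
\end{proof}

\section{Realizing long random paths in dimension 4}\label{sec:four}

In dimension $4$ there is no spare coordinate $w$, so every reset of the slow
digit needs facets of its own. We still gain, because a random path spreads
out only by about $\sqrt g$ in $g$ steps. About $\sqrt g$ new facets then
suffice to undo a drift of length~$g$.

\subsection{Bevelling a ridge}

\begin{lemma}\label{lem:bevel}
Let $R=F\cap F'$ be a ridge of a polytope with an objective function, and let
$G\ge1$. One can add $G$ facets so that each vertex $v$ of $R$ is replaced by
a path $v_0,\dots,v_G$, and each edge $uv$ of $R$ by the edges $u_jv_j$, with
the following properties.
\begin{enumerate}
\item[(a)] The edge at $v$ that lies in $F$ but not in $R$ is now attached to
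  $v_0$. The one that lies in $F'$ but not in $R$ is attached to~$v_G$.
\item[(b)] All old edges and their copies keep their directions.
\item[(c)] The path is directed from $v_0$ to $v_G$ if the edge in $F'$ from
  (a) is outgoing at $v$, and from $v_G$ to $v_0$ otherwise.
\end{enumerate}
\end{lemma}

We call this \emph{bevelling $R$ towards $F'$}.

\begin{proof}
Let $x,x'$ be the slacks of $F,F'$. Cut off the corner of the quadrant
$x,x'\ge0$ along the convex chain through the points
$\big(\e j/G,\ \e\eta(1-j/G)^2\big)$, $0\le j\le G$. For small $\eta>0$, each
edge $v_jv_{j+1}$ is nearly parallel to the edge in $F'$, which gives~(c). For
small $\e>0$, statements (a) and (b) hold.
\end{proof}

\subsection{The polytope}

Let
\[
  g=\big\lceil n^{2/3}(\log n)^{1/3}\big\rceil,\quad
  q=\big\lceil C\sqrt{g\log n}\,\big\rceil,\quad G=g+2q,\quad
  K=\lfloor cn/g\rfloor,\quad N=Kg,
\]
where $C$ is a large constant and $c>0$ is a small one, chosen after~$C$.
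Apply Lemma~\ref{lem:product} to $Q=X_N$ with the height as objective
function, and to $X_K$ with $\sigma(j)=(-1)^j$.

The $2$-faces $X_N\times\{s\}$, for the $K-1$ vertices $s$ on the right side
of $X_K$ between the poles, are the \emph{stages}. The direction of $X_N$ is
reversed from each stage to the next. Write a stage as $R=F\cap F'$, where $F$
contains the edges arriving from below in $X_K$ and $F'$ contains those
leaving upwards. A vertex of $R$ whose height in $X_N$ is one of
$g,2g,\dots,N-g$ is a \emph{station}.

A station $v$ has an incoming and an outgoing edge in $R$, labelled
$\tin$ and $\tout$. It also has an incoming edge in $F$, labelled $\tprev$,
and an outgoing edge in $F'$, labelled $\tnext$. Let $A$ be the facet that
contains the edges $\tin$, $\tprev$ and $\tnext$. We modify each station in
three steps, and compare vertices by their objective values.
\begin{enumerate}
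\item Truncate $v$ so that the new vertices, named after their edges, satisfy
  \[
    v_\tin<v_\tprev<v_\tnext<v_\tout.
  \]
\item Truncate $v_\tin$ by a facet $Y$. This creates a vertex $u_\tin$ on its
  only incoming edge, and vertices $u_\tprev,u_\tnext,u_\tout$ on its edges to
  $v_\tprev,v_\tnext,v_\tout$. These three edges are outgoing, so we may
  choose the cut such that
  \[
    u_\tin<u_\tnext<u_\tprev<u_\tout.
  \]
\item Bevel the triangle $A\cap Y$, which has vertices
  $u_\tin,u_\tnext,u_\tprev$, towards $Y$ with $10q$ facets. Each of its
  vertices $u$ becomes a path $u^0,\dots,u^{10q}$. All three paths are
  directed forward and continue to $u_\tout$, because $u_\tout$ is the highest
  vertex of~$Y$.
\end{enumerate}
Along the stage, the station has now been replaced by the sequence
\[
  u_\tin^0,\ \dots,\ u_\tin^{10q},\ u_\tout,\ v_\tout .
\]

Finally, bevel each stage towards $F'$ with $G$ facets. We call the index
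$j\in\{0,\dots,G\}$ of a resulting vertex its \emph{lane}. By
Lemma~\ref{lem:bevel}(c), the edges between lanes are directed as follows.
\begin{itemize}
\item They increase the lane at all unmodified vertices of the stage.
\item They increase the lane at each $u_\tin^r$, whose edge in $F'$ leads up
  to $u_\tnext^r$.
\item They decrease the lane at $u_\tout$ and at $v_\tout$, whose edges in
  $F'$ come from the lower vertices $u_\tnext^{10q}$ and $v_\tnext$.
\end{itemize}
The number of facets is $O(N+KG+K^2q)$. Since $g^2=\Theta(nq/C)$, this is at
most $n$ if $c$ is small enough.

\subsection{Following the random path}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Start in lane $0$ at the source of the first stage. We show that with high
probability the path enters every stage in lane $0$ at its source, and leaves
every station it meets in lane~$0$.

\emph{Between stations.} Suppose that the path has just entered a stage, or
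left a station, in lane~$0$. It has $g-1$ unmodified vertices to pass before
it meets the next station or the sink of the stage. At each of them, as long
as its lane is less than $G$, it gains a lane or moves on along the stage,
with probability $\frac12$ each. The number of lanes gained is thus a sum of
$g-1$ independent geometric variables of mean~$1$. At the source of the stage
there is one more such variable, of mean~$\frac12$. If $C$ is large,
Chernoff's bound shows that with probability $1-O(n^{-2})$ the path arrives in
a lane $j$ with $g-q\le j\le g+q$.

\emph{At a station.} Regard $u_\tnext^r$ as lane $G+1$ and $u_\tprev^r$ as
lane $G+2$ of \emph{row}~$r$, whose lanes $0,\dots,G$ are the copies of
$u_\tin^r$. The path enters in row $0$ and lane $j>0$. In lanes $1,\dots,G+1$
there are exactly two outgoing edges, one to the next lane and one to the next
row. The only exception is the vertex $u_\tnext^0$, which has a third edge, to
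$v_\tnext$. Here $u_\tout$ is counted as the row after row~$10q$.

Since $j\le G-q$, the path visits $u_\tnext^0$ with probability at most
$2^{-q}$. Since $j\ge G-3q$, it needs at most $3q+2$ lane steps to reach lane
$G+2$. With probability $1-e^{-\Omega(q)}$ it makes these before it has made
$10q$ row steps. It is then at a vertex $u_\tprev^r$ with $r\ge1$. From there
on each vertex has a single outgoing edge. The path runs to $u_\tprev^{10q}$,
and then along an edge in $F$ to lane $0$ of $u_\tout$. It continues to lane
$0$ of $v_\tout$, and leaves the station in lane~$0$.

\emph{At the sink of a stage.} Here the path can only run through the
remaining lanes. It then enters the next stage in lane $0$, at the source of
that stage.

The path meets fewer than $K^2\le n$ stations, so with probability $1-O(1/n)$
all of these events occur. It then traverses each of the $K-1$ stages from
source to sink, and has at least
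\[
  (K-1)N\ =\ \Omega(n^2/g)\ =\ \Omega\big(n^{4/3}/(\log n)^{1/3}\big)
\]
steps. This completes the proof of Theorem~\ref{thm:four} and of the Main
Theorem.
\end{proof}

\end{document}
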